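# The Furth–Killeen–Rosenbluth and Rutherford laws for the resistive tearing instability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the classical growth laws of the tearing instability for symmetric periodic current sheets in two-dimensional incompressible MHD with small resistivity $\eta$. For the linearized inviscid problem we obtain the Furth–Killeen–Rosenbluth rate $\eta^{3/5}$ with its exact constant. For the unforced nonlinear equations we prove exponential growth at the predicted order, uniformly in the viscosity. If the magnetic Prandtl number is bounded below, the magnetic islands then have area $\eta t$, up to constants and powers of $|\log(\eta t)|$, until they reach a size independent of $\eta$. This is Rutherford's law.

## 1. Introduction

On $\Omega=(\mathbb R/2\pi\mathbb Z)\times(\mathbb R/2\pi k^{-1}\mathbb Z)$, $k>0$, consider

$$
\partial_tu+u\cdot\nabla u+\nabla p=-\Delta\Psi\,\nabla\Psi+\nu\Delta u,\qquad \operatorname{div}u=0,\qquad \partial_t\Psi+u\cdot\nabla\Psi=\eta\Delta\Psi. \tag{1}
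$$

The magnetic field is $B=\nabla^\perp\Psi=(-\Psi_y,\Psi_x)$. Throughout, $\tau=\eta t$.

Fix a smooth even function $\bar\Psi_0(x)$, put $b=\bar\Psi_0'$, and assume that the smooth function $b(x)/\sin x$ is everywhere negative. Then $u=0$, $\bar\Psi=e^{\tau\partial_x^2}\bar\Psi_0$ is a slowly diffusing current sheet. Its field reverses on $\Gamma=\{x=x_1\}\cup\{x=x_2\}$, where $x_1=0$ and $x_2=\pi$. Set

$$
V=b''/b,\qquad L=-\partial_x^2+V,\qquad H=-\Delta+V .
$$

The potential $V$ is smooth. Since $Lb=0$ and $b$ changes sign, the lowest eigenvalue $-k_c^2$ of $L$ is negative. The *tearing index* is the symmetric $2\times2$ matrix $\boldsymbol\Delta'$ given by

$$
\mathbf g\cdot\boldsymbol\Delta'\mathbf g=-\min\{\langle (L+k^2)g,g\rangle:\ g\in H^1,\ (g(0),g(\pi))=\mathbf g\}.
$$

The vector $\boldsymbol\Delta'\mathbf g$ lists the jumps of $g'$ for the minimizer. The matrix has a positive eigenvalue exactly when $k<k_c$.

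### Previous results

Furth, Killeen and Rosenbluth [1] predicted by matched asymptotics that a positive tearing index produces growth at rate $\eta^{3/5}$. When viscosity dominates, the predicted rate is $\eta^{5/6}\nu^{-1/6}$; see Porcelli [2]. Rutherford [3] predicted that the exponential phase is followed by a nonlinear phase in which the island width grows like $\eta t$. These laws are supported by systematic formal expansions [4] and by simulations [5].

The closest rigorous results are the following.

- Barston [6] and Tasso [7] gave energy principles for the linear stability of steady resistive equilibria.
- Cai, Han and Zhao [8] proved nonlinear stability of sheared fields that do not vanish, for $\eta=0<\nu$.
- Caro, Ciampa and Lucà [9] constructed solutions of (1) whose field lines change topology. Ciampa and Lucà [10] obtained reconnection faster than diffusion by using dissipation-enhancing flows.
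- For models with electron inertia instead of resistivity, Constantin and Hu [11] proved reconnection, and Choi [12] proved linear and nonlinear instability of a sinusoidal sheet at fixed skin depth.

To my knowledge, neither the asymptotic formula of [1] nor either of the two nonlinear growth laws has been proved before.

### Results

The eigenvalue problem of [1] is the linearization of (1) at the frozen profile $\bar\Psi_0$ with $\nu=0$. For flux $\psi(x)e^{\lambda t+iky}$ and stream function $-iv(x)e^{\lambda t+iky}$ it reads

$$
(\lambda+\eta A)\psi=kbv,\qquad \lambda Av=-kb(A+V)\psi,\qquad A=k^2-\partial_x^2. \tag{2}
$$

Let $c_*=2\pi\,\Gamma(3/4)/\Gamma(1/4)$ and $\beta_i=c_*(k|b'(x_i)|)^{-1/2}$.

**Theorem 1 (linear law).** *Let $\eta\to0$. For each positive eigenvalue $\sigma$ of $\operatorname{diag}(\beta_1,\beta_2)^{-1}\boldsymbol\Delta'$, problem (2) has an eigenvalue*
$$\lambda=(\sigma^{4/5}+o(1))\,\eta^{3/5},$$
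*which is real if $\sigma$ is simple. For each fixed $c>0$, all eigenvalues with $\operatorname{Re}\lambda\ge c\eta^{3/5}$ are of this form.*

For the nonlinear problem we consider smooth solutions with $\Psi$ even and $u$ odd under $(x,y)\mapsto(-x,-y)$. This symmetry is preserved by (1) and removes translations. For $\nu>0$, smooth solutions are global [13]. For $\nu=0$, our statements hold as long as the solution is smooth.

Write $\psi=\Psi-\bar\Psi$, let $\psi^{\rm av}$ be its average in $y$, and let $\|\cdot\|$ be the $L^2$ norm. Define

$$
Q^2=\|u\|^2+\|\psi\|_{H^1}^2,\qquad \epsilon=Q(0),\qquad R=\|\psi-\psi^{\rm av}\|_{L^2(\Gamma)}\le CQ .
$$

The quantity $R$ is the reconnected flux. An *island* is an open disc bounded by a contractible periodic orbit of $B$. Let $\mathcal A(t)$ be the area of the union of all islands. This area is conserved when $\eta=0$. Finally, put

$$
\delta=\max\{\eta^{2/5},(\eta\nu)^{1/6}\},\qquad \gamma=\eta/\delta=\min\{\eta^{3/5},\eta^{5/6}\nu^{-1/6}\}.
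$$

**Theorem 2 (upper bounds).** *There are $\tau_0,\epsilon_0,\eta_0,C>0$, depending only on $\bar\Psi_0$ and $k$, such that the following hold for $0<\eta\le\eta_0$, $0\le\nu\le1$, $\epsilon\le\epsilon_0$ and $0\le t\le\tau_0/\eta$.*

(a) $Q\le C(\epsilon+\tau^2)$.

(b) *If $\epsilon\le\delta^4$, then $Q\le C\epsilon e^{C\gamma t}$.*

(c) *If $k>k_c$, then $Q\le C\epsilon$.*

(d) $\mathcal A\le CQ^{1/2}|\log Q|^{1/4}$.

**Theorem 3 (lower bounds).** *Let $k<k_c$, and assume that $-m^2k^2$ is not an eigenvalue of $L$ for any integer $m\ge1$. There is $K>0$ such that for each $\alpha>0$ there are $\tau_0,\eta_0,c>0$ with the following property. Suppose that $0<\eta\le\eta_0$, $0\le\nu\le1$, $0<\epsilon\le\delta^4$, and that the initial perturbation satisfies*

$$
\|u_0\|^2+\langle H\psi_0,\psi_0\rangle+K\|\psi_0^{\rm av}\|^2\le-\alpha\epsilon^2. \tag{3}
$$

*Then for $0\le t\le\tau_0/\eta$,*

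$$
R\ge cQ,\qquad \mathcal A\ge cQ^{1/2},\qquad Q\ge c\min\{\epsilon e^{c\gamma t},\ \epsilon+\Phi(\tau)\}.
$$

*Here $\Phi(\tau)=\tau^{13/4}$ in general (Case I), and $\Phi(\tau)=\tau^2|\log\tau|^{-5/8}$ if $\nu\ge\alpha\eta$ (Case II).*

For small $\alpha$, condition (3) defines a cone with nonempty interior. It contains $u_0=0$, $\psi_0\propto g(x)\cos ky$, where $g$ is the ground state of $L$. For $\bar\Psi_0=\cos x$, the hypotheses on $k$ say that $k<1$ and $1/k\notin\mathbb N$.

Combining the two theorems gives the following.

**Corollary 4 (Rutherford's law).** *In Case II of Theorem 3, for $C\gamma^{-1}\log(1/\epsilon)\le t\le\tau_0/\eta$,*

$$
c\,\tau^2|\log\tau|^{-5/8}\le R\le C\tau^2,\qquad c\,\tau|\log\tau|^{-5/16}\le\mathcal A\le C\tau|\log\tau|^{1/4}.
$$

*In both cases, if $\epsilon\ge e^{-c\tau_0/\delta}$, then at $t=\tau_0/\eta$ both $R$ and $\mathcal A$ exceed a positive constant independent of $\eta,\nu,\epsilon$.*

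I do not obtain Rutherford's numerical constant or remove the logarithms. For $\nu\ll\eta$ the exponential rate has the sharp order, but the lower bound in the algebraic phase does not match the upper bound.

### Method

The starting point is the reduction used by Choi [12]. At a purely magnetic equilibrium, eliminating the velocity leaves a positive operator times a self-adjoint operator of finite negative index, and that index decides instability. With resistivity the positive factor depends on $\lambda$. Theorem 1 follows by computing its singular limit.

For the nonlinear problem we use the same indefinite form as an energy–Casimir functional [14]. As in dissipation-induced instability [15], dissipating a negative energy forces growth. Two new estimates determine the rate. Casimirs localized at $\Gamma$ limit the speed of reconnection (Lemma 5). Testing the momentum equation along the actual field lines shows that reconnected flux forces dissipation (Lemmas 6 and 7).

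Below, $c$ and $C$ depend only on $\bar\Psi_0,k,\alpha$. They do not deteriorate when $\tau_0,\epsilon_0,\eta_0$ are decreased.

## 2. Proof of Theorem 1

Let $X_0=\{g\in H^1(\mathbb R/2\pi\mathbb Z):g(0)=g(\pi)=0\}$. For $g$ vanishing near $0$ and $\pi$ we have $\langle Lg,g\rangle=\int b^2|(g/b)'|^2$. Hence $L\ge0$ on $X_0$, and $L+m^2k^2$ is coercive there for $m\geq 1$. For $m$ larger than some $m_0\geq1$ it is coercive on all of $H^1$. Subtracting a smooth extension of the two boundary values gives, for all $m\ge1$,

$$
\langle(L+m^2k^2)g,g\rangle\ge c(\|g'\|^2+m^2\|g\|^2)-C\,\mathbf 1_{m\le m_0}\,(|g(0)|^2+|g(\pi)|^2). \tag{4}
$$

In this section $\delta=\eta^{2/5}$ and $\lambda=\Lambda\delta^{3/2}$ with $\operatorname{Re}\Lambda>0$. Eliminating $v$ shows that (2) is equivalent to

$$
(L+k^2)\psi+\mathcal K_\delta(\Lambda)(1-\delta V/\Lambda)\psi=0,\qquad \mathcal K_\delta(\Lambda)=\Lambda^2\big(\delta\Lambda+k^2\delta^{-3}\,bA^{-1}b\big)^{-1}. \tag{5}
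$$

We claim that, in the norm of forms on $H^1$ and locally uniformly in $\Lambda$,

$$
p_\delta(g):=\langle\mathcal K_\delta(\Lambda)g,g\rangle\longrightarrow\Lambda^{5/4}\sum_i\beta_i|g(x_i)|^2. \tag{6}
$$

**The inner problem.** Let
$$Y(X)=\frac X2\int_0^1e^{-\mu X^2/2}(1-\mu^2)^{-1/4}\,d\mu .$$
Then
$$-Y''+X^2Y=-X\int_0^1\partial_\mu\big[(1-\mu^2)^{3/4}e^{-\mu X^2/2}\big]d\mu=X,$$
and
$$
1-XY=-Y''/X=\tfrac12\int_0^1(3\mu-\mu^2X^2)e^{-\mu X^2/2}(1-\mu^2)^{-1/4}d\mu=O(X^{-4}).
$$
Thus $Y\in H^1(\mathbb R)$ minimizes the convex functional $\int_{\mathbb R}(1-XY)^2+Y'^2$. Integration by parts shows that the minimum equals
$$
\int_{\mathbb R}(1-XY)\,dX=\sqrt{2\pi}\int_0^1\mu^{1/2}(1-\mu^2)^{-1/4}d\mu=\sqrt2\,\Gamma(3/4)^2=c_*.
$$

**Proof of (6).** First let $\Lambda>0$. Completing the square gives
$$
p_\delta(g)=\min_{v\in H^1}\Big\{\frac\Lambda\delta\|g-bv\|^2+\frac{\Lambda^2\delta^3}{k^2}\langle Av,v\rangle\Big\}.
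$$
For $g\in X_0$, take $v=bg/(b^2+\delta^2)$. Then $|g-bv|\le\delta|g/b|$ and $|v|+|v'|\le C\delta^{-1}(|g'|+|g/b|)$. Hardy's inequality gives $p_\delta(g)\le C_\Lambda\delta\|g\|_{H^1}^2$.

Since $\sqrt{p_\delta}$ is a seminorm, it remains to treat $g=\sum g(x_i)\zeta_i$, where the $\zeta_i$ are fixed cutoffs with disjoint supports and $\zeta_i=1$ near $x_i$. Put
$$\ell_i=\delta\Lambda^{1/4}(k|b'(x_i)|)^{-1/2},\qquad X_i=(x-x_i)/\ell_i.$$
The trial function $v=\sum g(x_i)\zeta_iX_iY(X_i)/b$ gives
$$\limsup p_\delta(g)\le\sum_i c_*\Lambda(\ell_i/\delta)|g(x_i)|^2,$$
which is the right side of (6). Conversely, if $v$ is the minimizer, the functions $b'(x_i)\ell_i\,v(x_i+\ell_iX)$ are bounded in $H^1_{\rm loc}(\mathbb R)$. Weak lower semicontinuity and the minimality of $Y$ give the matching lower bound.

For complex $\Lambda$, we have $|\delta\Lambda+s|\ge\min(1,\operatorname{Re}\Lambda)(\delta+s)$ for $s\ge0$. By the spectral theorem and the case $\Lambda=1$, the holomorphic family $\mathcal K_\delta(\Lambda):H^1\to H^{-1}$ is locally bounded, uniformly in $\delta$. Vitali's theorem now gives (6).

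**The eigenvalues.** By (4) and (6), for $\Lambda$ in a compact set and $\delta$ small we can eliminate the $X_0$ component of $\psi$ in (5). The resulting $2\times2$ Schur complement is holomorphic in $\Lambda$ and converges to
$$-\boldsymbol\Delta'+\Lambda^{5/4}\operatorname{diag}(\beta_1,\beta_2).$$
The eigenvalues of $\operatorname{diag}(\beta_1,\beta_2)^{-1}\boldsymbol\Delta'$ are real, and $|\arg\Lambda^{5/4}|<\pi$. So the limiting determinant vanishes exactly at the points $\sigma^{4/5}$ with $\sigma>0$. Hurwitz's theorem proves Theorem 1 on compact sets of $\Lambda$. Near a simple zero, conjugation symmetry makes the unique root real.

It remains to bound $|\Lambda|$ when $\operatorname{Re}\Lambda\ge c$. Normalize $\|v\|_{H^1}^2+\|\psi\|_{H^1}^2=1$. From (2),
$$
\operatorname{Re}\lambda\,\big[\langle Av,v\rangle+\langle(L+k^2)\psi,\psi\rangle\big]=-\eta\operatorname{Re}\langle A\psi,(A+V)\psi\rangle\le-\tfrac\eta2\|A\psi\|^2+C\eta .
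$$
The bracket is therefore at most $o(1)$, so (4) gives $|\psi(x_i)|\ge c$ for some $i$. Also $\eta\|A\psi\|^2\le C|\lambda|$.

Average the first equation of (2) over $|x-x_i|<\delta$. Since $b$ is odd about $x_i$, the average of $bv$ is $O(\delta^{3/2})$. We obtain $|\lambda|\le C\delta^{3/2}+C(\delta^{3/2}|\lambda|)^{1/2}$, so $|\Lambda|\le C$. ∎

## 3. Energy and Casimirs

In Sections 3–7, $\tau$ and $Q$ are small. Section 4 shows that $Q$ stays small.

### Relabeling the flux

Since $\bar\Psi$ is smooth and even, $\bar\Psi=P(\tau,\cos x)$ with $P$ smooth. For small $\tau$ we have $P_s(\tau,s)>0$ on $[-1,1]$. Extend $P$ smoothly to $s\in\mathbb R$ with $P_s\ge c$ and $P=s$ for large $|s|$.

Let $S(\tau,\cdot)$ be the inverse of $P(\tau,\cdot)$, and define $f(\tau,P(\tau,s))=P_\tau(\tau,s)$. Primes on $S$ and $f$ denote derivatives in the second variable. Then
$$\bar\Psi_{xx}=f(\tau,\bar\Psi),\qquad V=f'(0,\bar\Psi_0),\qquad S_\tau+fS'=0.$$
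Set
$$
\Theta=S(\tau,\Psi)=\cos x+\theta,\qquad J=-\Delta\Psi+f(\tau,\Psi),\qquad D_t=\partial_t+u\cdot\nabla .
$$
After a change of pressure, (1) becomes

$$
D_tu+\nabla p=J\nabla\Psi+\nu\Delta u,\qquad D_t\Theta=-\eta S'J. \tag{7}
$$

Pointwise, $|\theta|$ and $|\psi|$ are comparable, and

$$
\theta=\frac{\psi}{P_s(0,\cos x)}+O(\tau|\psi|+\psi^2),\qquad J=H\psi+O(\tau|\psi|+\psi^2),\qquad J=-\Delta\psi+O(|\psi|). \tag{8}
$$

The chain rule and the inequality $\|\nabla\psi\|_{L^4}^2\le C\|\psi\|_{H^1}\|\psi\|_{H^2}$ give

$$
\|\theta\|_{H^1}+\|J\|_{H^{-1}}\le CQ,\qquad \|\psi\|_{H^2}+\|\theta\|_{H^2}\le C(Q+\|J\|). \tag{9}
$$

Since $u$ is odd, $\|u\|_{H^1}\le C\|\nabla u\|$. We also use the trace bounds, valid for $p<\infty$,

$$
\sup_x\|v(x,\cdot)\|_{L^p_y}\le C_p\|v\|_{H^1},\qquad \|v(x,\cdot)-v(x',\cdot)\|_{L^2_y}\le|x-x'|^{1/2}\|v\|_{H^1}. \tag{10}
$$

### The energy

Let
$$
E_0=\|u\|^2+\|\nabla\psi\|^2+2\int_\Omega\int_0^{\psi}\big[f(\tau,\bar\Psi+z)-f(\tau,\bar\Psi)\big]dz,\qquad D=\nu\|\nabla u\|^2+\eta\|J\|^2 .
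$$
We have $\dot E_0=2\langle u,u_t\rangle+2\langle J,\psi_t\rangle+O(\eta Q^2)$ and $\psi_t=-u\cdot\nabla\Psi+\eta\Delta\psi$. The terms $\langle J,u\cdot\nabla\Psi\rangle$ cancel exactly, so
$$\dot E_0=-2D+O(\eta Q\|J\|+\eta Q^2).$$

Choose $\Pi_n\in C_c^\infty(\mathbb R)$ with $\Pi_n'(\cos x)=\cos nx$, and put $I_n=\int[\Pi_n(\Theta)-\Pi_n(\cos x)]$. Then $I_n=\langle\theta,\cos nx\rangle+O(Q^2)$, and $|\dot I_n|\le C_n\eta\|J\|$ by (7). Define
$$E=E_0+K_0\sum_{n=0}^{n_0}I_n^2.$$
With $\varrho=1/P_s(0,\cos x)$, we have

$$
E=\|u\|^2+\langle H\psi,\psi\rangle+K_0\sum_{n\le n_0}\langle\varrho\psi^{\rm av},\cos nx\rangle^2+O(\tau Q^2+Q^3). \tag{11}
$$

The function $\psi^{\rm av}$ is even, so
$$\|\psi^{\rm av}\|^2\le C\sum_{n\le n_0}\langle\varrho\psi^{\rm av},\cos nx\rangle^2+Cn_0^{-2}\|\psi^{\rm av}\|^2_{H^1}.$$
We can therefore fix $n_0$ and $K_0$ so that the quadratic form in (11) is $H^1$-coercive on $\psi^{\rm av}$.

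Let $r$ be the finite vector with entries
$$\int\psi(x_i,y)\cos(mky)\,dy,\qquad i=1,2,\quad 1\le m\le m_0.$$
The corresponding sine coefficients vanish by symmetry. Note that $|r|\le CR$ and $|r|\le C\|\theta\|_{L^2(\Gamma)}$. Applying (4) to the nonzero Fourier modes in $y$, we find $c_0>0$ such that

$$
|E|\le CQ^2,\qquad E\ge2c_0Q^2-C|r|^2,\qquad \dot E\le-D+C\eta Q^2. \tag{12}
$$

### Casimirs localized at $\Gamma$

**Lemma 5.** *For $0<\ell\le1$ there are functionals $\mathcal C$ and $a$ of $\Theta$ such that, whenever $Q\le\ell^2$,*

$$
\big|\mathcal C-\|\theta\|_{L^2(\Gamma)}^2\big|\le C(\ell^{5/2}Q+\ell^{-2}Q^3),\qquad |\dot{\mathcal C}|\le C\eta\ell^{3/2}\|J\|, \tag{13}
$$

$$
|a-r|\le C(\ell^{1/2}+\tau+\ell^{-2}Q)Q, \tag{14}
$$

$$
|\dot a|\le C\min\{\ell^{3/2}Q,\ (\ell^{5/2}+Q)\|\nabla u\|\}+C\eta\ell^{-1/2}\|J\|. \tag{15}
$$

*Proof.* We treat the circle $x=0$. For $x=\pi$, replace $\Theta$ by $-\Theta$ and adjust signs. Put $d=(1-\cos x)/\ell^2$ and $z=\theta/\ell^2$, so that $d-z=(1-\Theta)/\ell^2$.

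For $F\in C_c^\infty(0,1)$ and $n\ge1$,

$$
\Big|F(d-z)-\sum_{j<n}F^{(j)}(d)\frac{(-z)^j}{j!}\Big|\le\frac{C|z|^n}{(1+d)^n}. \tag{16}
$$

For $d\le2$ this is Taylor's theorem. For $d>2$ the sum vanishes, and $F(d-z)\ne0$ forces $|z|\ge d/2$.

Since $\int(1+d)^{-1}dx\le C\ell$, (10) shows that the right side of (16) has integral at most $C\ell(Q/\ell^2)^n$. The case $n=1$, applied to $F$ and $F'$, also gives
$$\|F(d-z)\|+\|F'(d-z)\|\le C\ell^{1/2}.$$

The kernel $F_j=\ell^{-1}F^{(j)}(d)$ is $O(1/\ell)$ and is supported in $|x|\le C\ell$. Its integral in $x$ is $\mu_j+O(\ell^2)$, where $\mu_j=\int_{\mathbb R}F^{(j)}(s^2/2)\,ds$. By (10),

$$
\Big\|\int F_jv\,dx-\mu_jv(0,\cdot)\Big\|_{L^2_y}\le C\ell^{1/2}\|v\|_{H^1},\qquad \int_\Omega F_2\theta^2=\mu_2\|\theta(0,\cdot)\|_{L^2_y}^2+O(\ell^{1/2}Q^2). \tag{17}
$$

Each $\mu_j$ is a nonzero multiple of $\int F(s)s^{-j-1/2}ds$. We may thus prescribe $\mu_0,\mu_1,\mu_2$ freely.

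Take $\mu_1=0$ and $\mu_2=2$. The contribution of this circle to $\mathcal C$ is defined as
$$
\ell^3\int_\Omega[F(d-z)-F(d)]=-\ell^2\int F_1\theta+\tfrac12\int F_2\theta^2+O(\ell^{-2}Q^3).
$$
By (7), its time derivative is $\eta\ell\int F'(d-z)S'J$. Together with (17), this proves (13).

Now take $\mu_0=0$, $\mu_1=-1$ and $e=\cos mky$. The corresponding entry of $a$ is $P_s(0,1)$ times
$$
\ell\int_\Omega F(d-z)e=-\int F_1\theta e+O(\ell^{-2}Q^2).
$$
So (14) follows from (17) and (8). The time derivative of the left side is
$$
\ell\int F(d-z)u_2e'+\eta\ell^{-1}\int F'(d-z)S'Je .
$$
These terms are $O(\ell^{3/2}Q)$ and $O(\eta\ell^{-1/2}\|J\|)$. By (16) and (10), the first term also equals $\ell^2\int F_0u_2e'+O(Q\|u\|_{H^1})$. By (17) this is $O((\ell^{5/2}+Q)\|\nabla u\|)$. ∎

## 4. Proof of Theorem 2(a)–(c)

Let $s<t\le\tau_0/\eta$. Suppose that $q=\max_{[s,t]}Q$ is small and positive, and is attained at $t'$. By (12),

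$$
\int_s^{t}D\le Cq^2,\qquad q^2\le CQ(s)^2+C\tau_0q^2+C|r(t')|^2. \tag{18}
$$

For small $\tau_0$ we absorb the term $C\tau_0q^2$.

**(a)** By (18), $\eta\int_s^t\|J\|\le Cq\sqrt{\eta(t-s)}$. Applying (13) at $s$ and $t'$ gives, for $q\le\ell^2\le 1$,
$$
q^2\le CQ(s)^2+C\ell^{5/2}q+C\ell^{-2}q^3+C\ell^{3/2}q\sqrt{\eta(t-s)}.
$$
Take $\ell^2$ to be a large fixed multiple of $q$. If $q$ is below a fixed threshold, the second and third terms on the right can be absorbed. Hence $q^2\le CQ(s)^2+Cq^{7/4}\sqrt{\eta(t-s)}$, and so

$$
Q(t)\le C_1\big(Q(s)+\eta^2(t-s)^2\big). \tag{19}
$$

For small $\epsilon_0$ and $\tau_0$, continuity and (19) with $s=0$ keep $Q$ below the threshold on $[0,\tau_0/\eta]$. This proves (a), and (19) holds throughout that interval.

**(b)** Suppose $q\le\delta^{5/2}$, and take $\ell=\delta$ in Lemma 5. If $\delta=\eta^{2/5}$, then $\delta^{3/2}=\gamma$. Otherwise $\delta^{5/2}=\sqrt{\gamma\nu}$. In either case (15) gives $|\dot a|\le C\gamma Q+C\sqrt{\gamma D}$. By (14) and (18),
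$$
q\le CQ(s)+C\Big(\delta^{1/2}+\tau_0+\gamma(t-s)+\sqrt{\gamma(t-s)}\Big)q .
$$
Thus $q\le CQ(s)$ when $\gamma(t-s)\le c$. Iterating gives $Q\le C\epsilon e^{C\gamma t}$ until $Q$ first reaches $\delta^{5/2}$.

From that time on, $Ce^{C\gamma t}\ge\delta^{5/2}/\epsilon\ge\epsilon^{-3/8}$. Hence $\epsilon(Ce^{C\gamma t})^3\ge1\ge Q$, and (b) holds with a larger constant.

**(c)** If $k>k_c$, then $H$ is coercive on all nonzero modes in $y$. So $E\ge cQ^2$ and $\dot E\le C\eta E$. ∎

## 5. Reconnected flux forces dissipation

Assume the hypotheses of Theorem 3. For a width $w$ with $\delta\le w\le1/10$, put
$$
N=(wD/\eta)^{1/2},\qquad q_w=\begin{cases}w^3&\text{in Case I},\\ w^2|\log w|^{-1/2}&\text{in Case II}.\end{cases}
$$
Since $w^6\ge\eta\nu$, we have

$$
w^{1/2}\|J\|\le N,\qquad \nu w^{-5/2}\|\nabla u\|\le N,\qquad\text{and in Case II}\quad w^{1/2}\|\nabla u\|\le CN. \tag{20}
$$

We use Trudinger's inequality [16], $\int_\Omega\exp(cv^2/\|v\|_{H^1}^2)\le C$. It implies that the set $\mathcal B=\{|\theta|>w^2/2\}$ satisfies

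$$
|\mathcal B|\le C\exp(-cw^4/Q^2). \tag{21}
$$

**Lemma 6.** *For each such $w$ there is a vector-valued functional $M$ of $(u,\Theta)$ such that, for all small $\kappa>0$ and whenever $Q\le\kappa q_w$,*
$$
|M|\le Cw^{-3/2}Q,\qquad |\dot M-r|\le C(\tau+\kappa)Q+CN+Cw^{-2}N^2 .
$$
*The constant $C$ is independent of $w$ and $\kappa$.*

*Proof.* Fix an entry of $r$, with indices $(i,m)$, and denote it again by $r$. By hypothesis $L+m^2k^2$ is invertible. Let $g_1$ be its Green's function with pole $x_i$, and put $g=g_1(x)\cos mky$. Then $g$ is Lipschitz and $\langle H\psi,g\rangle=r$. Let
$$
h=\operatorname{sgn}(\sin x)\,\frac{g_1(x)\sin mky}{mk\,P_s(0,\cos x)} .
$$
All derivatives of $h$ are bounded off $\Gamma$.

Choose a smooth function $\zeta$ with $\zeta=0$ on $(-\infty,4]$ and $\zeta=1$ on $[9,\infty)$. Define
$$G(s)=(1-s^2)^{-1/2}\zeta\big((1-s^2)/w^2\big)$$
for $|s|<1$, and $G=0$ otherwise. Put $\rho=w+|\sin x|$.

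If $|s-\cos x|\le w^2$, then $|1-s^2-\sin^2x|\le3w^2$. For such $s$ it follows that $G(s)=0$ when $|\sin x|\le w$, and that $|G^{(j)}(s)|\le C\rho^{-1-2j}$. Also $\|\rho^{-j}\|\le Cw^{1/2-j}$ for $j\ge1$.

Let $\tilde g=g\,P_s(\tau,\cos x)/P_s(0,\cos x)$, and define
$$
g_w:=-G(\cos x)\,h_y\,\bar\Psi_x=\zeta(\sin^2x/w^2)\,\tilde g .
$$
We have $\|\tilde g-g\|_{H^1}\le C\tau$ and $\|g_w-\tilde g\|\le Cw^{1/2}$. So (8), (9) and (20) give

$$
\langle J,g_w\rangle=r+O(\tau Q+Q^2+N). \tag{22}
$$

In both cases the entry of $M$ will be $\langle u,\xi\rangle$, with $\xi=\nabla^\perp\chi$ and $\chi$ smooth.

**Case I.** Take $\chi=G(\cos x)h$. Then $|\xi|\le C\rho^{-2}$, $|\nabla\xi|\le C\rho^{-3}$ and $\xi\cdot\nabla\bar\Psi=g_w$. The bound on $M$ follows. By (7),
$$
\dot M=\langle J,g_w\rangle+\langle J,\xi\cdot\nabla\psi\rangle+\int u\otimes u:\nabla\xi-\nu\langle\nabla u,\nabla\xi\rangle .
$$
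The last three terms are bounded by
$$Cw^{-2}Q\|J\|+Cw^{-3}Q^2+C\nu w^{-5/2}\|\nabla u\|\le C\kappa Q+CN.$$
With (22), this proves Case I.

**Case II.** We now adapt $\chi$ to the actual field lines. Choose $\phi\in C_c^\infty(\mathbb R)$ with $|\phi|\le1$ and $\phi(z)=z$ for $|z|\le1/2$. Set
$$
\tilde\Theta=\cos x+w^2\phi(\theta/w^2),\qquad \chi=G(\tilde\Theta)h .
$$
Below, $\phi'$ means $\phi'(\theta/w^2)$. It equals $1$ outside $\mathcal B$. For small $\kappa$, (21) gives $|\mathcal B|\le Cw^4$, and therefore

$$
\|\mathbf 1_{\mathcal B}v\|\le|\mathcal B|^{1/4}\|v\|_{L^4}\le Cw\|v\|_{H^1}. \tag{23}
$$

The chain rule gives
$$
|\nabla\chi|\le C(\rho^{-2}+w^{-3}|\nabla\theta|),\qquad |\nabla^2\chi|\le C(\rho^{-3}+w^{-3}|\nabla^2\theta|+w^{-5}|\nabla\theta|^2).
$$
Using $Q\le w^2$, (9) and $\|\nabla\theta\|_{L^4}^2\le CQ\|\theta\|_{H^2}$, we get
$$
\|\nabla\chi\|\le Cw^{-3/2},\qquad \|\Delta\chi\|\le C(w^{-5/2}+w^{-3}\|J\|).
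$$
The first estimate bounds $M$. With $\omega=\nabla^\perp\cdot u$ we have $M=-\langle\omega,\chi\rangle$, and the curl of (7) gives

$$
\dot M=-\langle J,B\cdot\nabla\chi\rangle-\langle\omega,D_t\chi\rangle-\nu\langle\omega,\Delta\chi\rangle. \tag{24}
$$

*The viscous term.* By (20) it is $O(N+w^{-1}N^2)$.

*The transport term.* By (7),
$$
D_t\chi=G(\tilde\Theta)\,u\cdot\nabla h-G'(\tilde\Theta)h\,\big[\eta\phi'S'J+(1-\phi')u_1\sin x\big].
$$
By (23), $\|D_t\chi\|\le C(w^{-1}\|\nabla u\|+\eta w^{-3}\|J\|)$. Since $\eta\le C\nu$, (20) gives $|\langle\omega,D_t\chi\rangle|\le Cw^{-2}N^2$.

*The Lorentz term.* Since $B\cdot\nabla\Theta=0$,
$$
-B\cdot\nabla\chi=G(\tilde\Theta)(h_x\psi_y-h_y\Psi_x)-G'(\tilde\Theta)h\,(1-\phi')\psi_y\sin x .
$$
This differs from $g_w$ by at most
$$C\big(w^2\rho^{-2}+w^{-1}|\nabla\psi|+w^{-2}\mathbf 1_{\mathcal B}|\nabla\psi|\big).$$
By (23) and (9), the $L^2$ norm of the difference is at most $C(w^{1/2}+w^{-1}\|J\|)$. So the first term of (24) equals $\langle J,g_w\rangle+O(N+w^{-2}N^2)$. Now apply (22). ∎

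**Lemma 7.** *There are $\kappa,w_0>0$ such that the following holds for small $\tau_0$. Let $\delta\le w\le w_0$ and $t\le\tau_0/\eta$. If $E\le c_0Q^2$ and $Q\le\kappa q_w$ on $[0,t]$, then*

$$
\eta\int_0^tQ^2\le C\eta w^{-3/2}\big(\epsilon^2+Q(t)^2\big)+Cw\int_0^tD. \tag{25}
$$

*Proof.* By (12), $|r|\ge c_1Q$ on $[0,t]$ for a fixed $c_1>0$. Take $a$ from Lemma 5 with $\ell=\kappa^{1/4}w$, so that $Q\le\kappa^{1/2}\ell^2$. By (14), (15) and $\eta\le w^{5/2}$,
$$
|a-r|\le C(w^{1/2}+\tau+\kappa^{1/2})Q,\qquad |\dot a||M|\le C\kappa^{3/8}Q^2+C\kappa^{-1/8}NQ .
$$
Also $|a|\le CQ\le Cw^2$. Lemma 6 therefore gives
$$
\frac d{dt}(a\cdot M)\ge|r|^2-C(\kappa^{3/8}+w^{1/2}+\tau)Q^2-C\kappa^{-1/8}NQ-CN^2 .
$$
Fix $\kappa$ small, and take $w_0$ and $\tau_0$ small. The right side is then at least $\frac12c_1^2Q^2-CN^2$. Integrate in time and use $|a\cdot M|\le Cw^{-3/2}Q^2$. ∎

## 6. Proof of the bounds on $R$ and $Q$ in Theorem 3

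**Step 1: the inequality $E\le c_0Q^2$ persists.** Choose $K$ so that the $K_0$-term in (11) is at most $K\|\psi^{\rm av}\|^2$. Then (3) gives $E(0)\le-\alpha\epsilon^2/2$ for small $\eta_0$.

Suppose $E\le c_0Q^2$ on $[0,t]$. For any $w$ admissible in Lemma 7, (12) and (25) give
$$
E(t)+\tfrac\alpha2\epsilon^2+\int_0^tD\le C\eta w^{-3/2}\big(\epsilon^2+Q(t)^2\big)+Cw\int_0^tD .
$$
Fix $w\le w_0$ with $Cw\le1/2$. By Theorem 2(a), this $w$ is admissible once $\tau_0$ and $\eta_0$ are small. Decreasing $\eta_0$ again, we obtain
$$
E(t)+\tfrac\alpha4\epsilon^2+\tfrac12\int_0^tD\le\tfrac12c_0Q(t)^2 .
$$
This strictly improves the assumption, so by continuity it holds on $[0,\tau_0/\eta]$. With (12), it yields $R\ge cQ$ and

$$
\epsilon^2+\int_0^tD\le CQ(t)^2. \tag{26}
$$

**Step 2: a monotone measure of size.** Define
$$Z(t)^5=\eta\int_0^tQ^2 .$$
We claim that

$$
q:=\max_{[0,t]}Q\le C\big(\epsilon+Z(t)^2\big). \tag{27}
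$$

We may assume $q=Q(t')>2C_1\epsilon$. Define $T>0$ by $C_1\eta^2T^2=q/2$. By (19), we have $t'\ge T$ and $Q\ge q/(2C_1)$ on $[t'-T,t']$. Hence $Z(t)^5\ge cq^{5/2}$, which proves (27).

**Step 3: the differential inequality.** Let $W(Z)=Z^{2/3}$ in Case I and $W(Z)=Z|\log Z|^{1/4}$ in Case II. For a given $t$, choose
$$w=C_2\big(\delta+W(Z(t))\big)$$
with $C_2$ large. In both cases $q_w\ge C_2^2\max(\delta^3,Z^2)$. By (27), we then have $Q\le\kappa q_w$ on $[0,t]$. Moreover $w\le w_0$ when $\tau_0$ and $\eta_0$ are small.

Apply (25) with this $w$, and use (26) and $\eta w^{-3/2}\le w$. This gives $Z^5\le CwQ(t)^2$. Since $5Z^4\dot Z=\eta Q^2$, we conclude that

$$
Q^2\ge\frac{cZ^5}{\delta+W(Z)},\qquad \dot Z\ge\frac{c\,\eta Z}{\delta+W(Z)}. \tag{28}
$$

The second inequality contains both the exponential and the algebraic phase.

**Step 4: integration.** By (26), $Q\ge c\epsilon$ at all times. This settles $t\le2/\gamma$. It also gives $Z(1/\gamma)\ge Z_1:=(c\delta\epsilon^2)^{1/5}$. Since $\epsilon\le\delta^4$, we have $W(Z_1)\le\delta$.

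For $t\ge2/\gamma$, integrate (28) from $1/\gamma$, using $\int_0^ZW(z)\,dz/z\le CW(Z)$. We find
$$
\delta\log(Z/Z_1)+CW(Z)\ge c\tau .
$$
So one of two alternatives holds.

*First alternative: $Z\ge Z_1e^{c\gamma t}$.* The function $z/(\delta+W(z))$ is increasing. Hence (28) gives
$$Q^2\ge cZ^4Z_1/\delta\ge c\epsilon^2e^{4c\gamma t}.$$

*Second alternative: $W=W(Z)\ge c\tau$.* Since $\tau\ge2\delta$, (28) gives $Q^2\ge cZ^5/W$. In Case I,
$$Z^5/W=W^{13/2}\ge c\tau^{13/2}.$$
In Case II we have $|\log Z|\le2|\log W|$, so
$$Z^5/W=W^4|\log Z|^{-5/4}\ge c\tau^4|\log\tau|^{-5/4}.$$

Together with $Q\ge c\epsilon$, this proves the lower bound on $Q$. ∎

## 7. The area of the islands

It remains to prove the two bounds on $\mathcal A$. Both concern a fixed time. Field lines are level curves of $\Theta=\cos x+\theta$, and any two islands are nested or disjoint.

**Proof of Theorem 2(d).** Let $w^2=C_3Q|\log Q|^{1/2}$, with $C_3$ so large that (21) gives $|\mathcal B|\le Cw^4$. Call $x$ *good* if $\max_y|\theta(x,y)|\le w^2$.

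If $x$ is not good, the function $(|\theta(x,\cdot)|-w^2/2)_+$ has $W^{1,1}$ norm at least $cw^2$. So the set of such $x$ has measure at most $Cw^{-2}|\mathcal B|^{1/2}Q\le CQ$.

Let $U$ be an island with $\Theta=s$ on $\partial U$. A circle $\{x=\text{const}\}$ is not contractible, so if it meets $U$ it also meets $\partial U$. Thus $|\cos x-s|\le w^2$ for every good $x$ in the projection of $U$ to the $x$-circle. This projection is therefore an interval of length at most $Cw$. It follows that the islands meeting $\Gamma$ cover an area at most $Cw$.

If $U$ does not meet $\Gamma$, then $\int_U\Theta_x=0$ gives $\int_U|\sin x|\le\int_U|\theta_x|$. This inequality passes to finite unions, and then to the union $U'$ of all such islands. Hence
$$c|U'|^2\le\int_{U'}|\sin x|\le C|U'|^{1/2}Q.$$
So $|U'|\le CQ^{2/3}\le Cw$. ∎

**Proof that $\mathcal A\ge cQ^{1/2}$ in Theorem 3.** We know that $R\ge cQ$. By (8) and (10), the trace $v$ of $\theta$ on one of the two circles of $\Gamma$ satisfies
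$$
\iint|v(y)-v(y')|^2\,dy\,dy'\ge cQ^2,\qquad \|v\|_{L^4}\le CQ .
$$
We take this circle to be $x=0$. The other case follows by using $-\Theta$.

Let $\mathcal Y=\{y:\|\theta(\cdot,y)\|_{H^1_x}\le C_4Q\}$. Its complement has measure at most $CC_4^{-2}$. For large $C_4$, Hölder's inequality shows that the double integral over $\mathcal Y\times\mathcal Y$ is still at least $cQ^2$. Moreover $|v|\le CQ$ on $\mathcal Y$. Consequently there are $y_*\in\mathcal Y$, a fixed $c_2>0$, and a set $\mathcal Y'\subset\mathcal Y$ with $|\mathcal Y'|\ge c$, such that
$$v\ge v(y_*)+4c_2Q\quad\text{on }\mathcal Y'.$$

On the circle $y=y_*$, with $|x|\le\pi$,
$$
\Theta\le\cos x+v(y_*)+CQ|x|^{1/2}\le1+v(y_*)+CQ^{4/3}.
$$
On a good circle $x=x_*$ with $\cos x_*\le0$, we have $\Theta\le1/2$.

By Sard's theorem, choose a regular value $s$ of $\Theta$ with $c_2Q<s-1-v(y_*)<2c_2Q$. The set $\{\Theta\ge s\}$ avoids both circles, so it lies in an open rectangle. Each component of $\{\Theta>s\}$ is therefore contained in the island enclosed by its outer boundary.

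Finally, $\{\Theta>s\}$ contains $\{|x|\le cQ^{1/2}\}\times\mathcal Y'$ for small $c$. Hence $\mathcal A\ge cQ^{1/2}$. ∎
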